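\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{booktabs,microtype,array}
\usepackage[authoryear,round]{natbib}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\bias}{bias}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\title{Sharp Bias Rates for Coin Flipping\\ with a Constant Fraction of Honest Parties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the optimal order of the bias of $r$-round coin flipping when a small fixed fraction of the parties is honest. Every protocol with $n\ge C\log(2r)$ parties can be biased by $\Omega(r^{-1/2})$ by a polynomial-size fail-stop adversary that corrupts statically, aborts once, and leaves at least $n/1000$ parties honest. Under standard cryptographic assumptions, a majority protocol attains this order whenever $n$ is at most a small constant multiple of $r$. To our knowledge, the best published lower bound for a constant honest fraction is Cleve's $\Omega(1/r)$. Our theorem also strengthens the bound of Beimel, Haitner, Makriyannis, and Omri, which reaches $r^{-1/2}$ up to logarithms for polynomially many parties, all but one of them corrupted. The proof combines random restrictions with the three-circles theorem to show that the backup values of a fair protocol have little Fourier weight at low degrees. As a consequence, $1/p$-secure computation of parity among $n\gtrsim\log p$ parties needs $\Omega(p^2)$ rounds at the same corruption threshold.
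\end{abstract}

\section{Introduction}
\label{sec:introduction}

In a coin-flipping protocol, $n$ parties exchange messages for $r$ rounds and agree on a bit, which they must output even if some of them stop participating. With broadcast and an honest majority, the bias of this bit can be made negligible \citep{RB89}. Without an honest majority, an efficient adversary can always cause bias $\Omega(1/r)$ \citep{Cleve86}. If a fixed fraction of the parties is honest, the majority protocol of \citet{ABCGM85}, as refined by \citet{BOO15}, has bias $O(r^{-1/2})$. For many parties and a small honest fraction, these results place the optimal bias between $r^{-1}$ and $r^{-1/2}$. We prove that $r^{-1/2}$ is the correct order, with no logarithmic loss, as soon as the number of parties is logarithmic in $r$.

Precisely, for every fixed $0<\gamma\le10^{-3}$ we obtain
\[
 \inf_{\Pi}\ \sup_{\mathsf A}\ \bias(\Pi,\mathsf A)\asymp\frac1{\sqrt r},
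 \qquad C\log(2r)\le n\le c'r,
\]
where $\Pi$ ranges over efficient $n$-party, $r$-round protocols and $\mathsf A$ over polynomial-size adversaries that leave at least $\gamma n$ parties honest. Our contribution is the lower bound. It is unconditional, has no upper restriction on $n$, and uses an adversary whose only deviation is to silence some of its parties in one round.

Protocols that improve on $r^{-1/2}$ give each set of parties a private, noisy \emph{backup value}, namely the bit that the set will output if everyone else stops. A large coalition can try to remove the noise by averaging over its own subsets. The difficulty is that the subsets whose backup values it can compute contain no honest party, whereas those whose backup values it can impose contain every honest party. When a constant fraction is honest, the two families are at linear Hamming distance. We connect them by a polynomial in one variable. Fairness bounds this polynomial on a real interval, and the quantity observed by the coalition is its value at a point outside the interval. The growth of the polynomial in the complex plane is governed by the low-degree Fourier weight of the backup values, and extrapolation bounds that weight by a fractional power of itself. Solving this inequality shows that the noise left after averaging is at most a constant times the bias, up to an error exponentially small in the number of blocks of parties.

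Table~\ref{tab:rates} compares the result with earlier bounds.

\begin{table}[ht]
\centering
\small
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{0.36\linewidth}ccc@{}}
\toprule
Regime & Earlier lower & Earlier upper & \textbf{This paper}\\
\midrule
Fixed honest fraction $\gamma\le10^{-3}$,\newline $C\log(2r)\le n\le c'r$
 & $r^{-1}$ & $r^{-1/2}$ & $\Theta(r^{-1/2})$\\
\addlinespace
One honest party, $n=\lceil C\log(2r)\rceil$
 & $r^{-1}$ & $r^{-1/2}\log r$ & $\Omega(r^{-1/2})$\\
\addlinespace
One honest party, $n\ge r^{\epsilon}$
 & $r^{-1/2}(\log r)^{-O(1/\epsilon)}$ & $nr^{-1/2}$ & $\Omega(r^{-1/2})$\\
\bottomrule
\end{tabular}
\caption{Orders of the bias, with $\epsilon>0$ fixed. The earlier lower bounds are from \citet{Cleve86} and \citet{BHMO18}, and the upper bounds from \citet{ABCGM85} and \citet{BOO15}.}
\label{tab:rates}
\end{table}

\citet{MNS09} showed that Cleve's bound is attained for two parties. \citet{BOO15} extended this to any constant number of parties of which fewer than two thirds are corrupted. Bias $r^{-1}$ up to logarithms was obtained for three parties by \citet{HT14}, and for a constant number of parties with fewer than three quarters corrupted by \citet{AO16}. \citet{BHLT17} improved on the majority protocol for up to $\frac12\log\log r$ parties and any number of corruptions. The guarantees of these protocols deteriorate quickly as the number of parties grows. Our theorem shows that with logarithmically many parties no improvement on $r^{-1/2}$ is possible, even under the promise that one party in a thousand is honest.

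The closest lower bound is that of \citet{BHMO18}. For $n\ge r^\epsilon$, they give an efficient fail-stop attack with bias $r^{-1/2}$ up to a power of $\log r$. It corrupts all parties but one. Applying it to groups of $\gamma n$ parties leaves only a constant number of groups, so it does not cover a fixed honest fraction. We take two ideas from their work: averaging backup values over subsets, and predicting the output from a short state that includes a running sum of squares. The second is their efficient substitute for the martingale argument of \citet{CI93}. Attacks through backup values go back to \citet{Cleve86}.

Our analytic tools are classical. Random restrictions are treated by \citet{OD14}. Complex-analytic extrapolation of this kind has been used for population recovery by \citet{PSW17} and \citet{DOS20}. The new steps are the spectral bound for backup values in Proposition~\ref{prop:spectral} and its use to pass from the values that a coalition can impose to those that it can observe.

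Section~\ref{sec:model} sets up the model, and Section~\ref{sec:rates} states the rates. We construct the attacks in Section~\ref{sec:attacks} and analyze them in Section~\ref{sec:lower}. Section~\ref{sec:consequences} gives the consequences for round complexity and partial fairness. The appendices contain the supporting proofs.

\section{Protocol model and backup values}
\label{sec:model}

A protocol $\Pi$ has $n$ parties and $r\ge1$ synchronous rounds, and may use both broadcast and private channels. The parties have independent random tapes, no inputs, and no correlated setup. Their next-message and output functions are defined also when messages are missing, and $|\Pi|$ denotes the total circuit size of these functions. After round $r$, each party outputs a bit.

We say that $\Pi$ has \emph{$\gamma$-agreement} if the following holds for every set $T$ of at least $\gamma n$ parties, every $0\le j\le r$, and all tapes: when the parties outside $T$ send nothing after round $j$, the parties in $T$ output the same bit. In particular, the uninterrupted execution has a common output $Y\in\{0,1\}$. Appendix~\ref{app:implementation} treats a negligible probability of disagreement.

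A \emph{static fail-stop adversary} $\mathsf A$ chooses the corrupted parties before the execution. They follow the protocol with correctly sampled tapes until $\mathsf A$ silences them. As usual, $\mathsf A$ is rushing: in each round it sees the messages addressed to its parties before it decides whether they speak. We put
\[
 \bias(\Pi,\mathsf A)=\left|\Prob(\text{the honest parties output }1)-\tfrac12\right|.
\]
Adversaries are nonuniform randomized circuits. There is no timing assumption within a round. Logarithms are natural, and $t_+=\max\{t,0\}$.

Fix $m\le n$ and split the parties into $m$ blocks, with sizes $n_1,\ldots,n_m$ that differ by at most one. For $0\le j<r$ and $x\in\{-1,1\}^m$, suppose that the blocks with $x_i=-1$ send nothing after round $j$. The \emph{backup value} $f_j(x)\in\{0,1\}$ is the resulting output of the lowest-numbered remaining party, or zero if no party remains. Set $f_r(x)=Y$ for all $x$. These are random functions, determined by the tapes. They have two basic properties.
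\begin{enumerate}
\item[(B1)] For $j<r$, the value $f_j(x)$ is determined by the tapes of the blocks with $x_i=1$ and the messages that they receive in rounds $1,\ldots,j$. An adversary controlling these blocks can compute it in round $j$ before speaking, or at the outset if $j=0$. Any nonempty coalition can compute $Y$ in round $r$ before speaking.
\item[(B2)] Suppose that at least $\gamma n$ parties are honest and that all of them lie in blocks with $x_i=1$. Then the adversary can \emph{impose} the output $f_j(x)$ by silencing the other blocks from round $j+1$ on. It may take this decision after receiving the messages of round $j+1$. Imposing $f_r(x)$ requires no action.
\end{enumerate}

Inner products and norms of functions on $\{-1,1\}^m$ refer to the uniform probability measure. Write $z^S=\prod_{i\in S}z_i$, and let
\[
 F_j(z)=\sum_{S\subseteq[m]}\widehat f_j(S)z^S,\qquad z\in\mathbb C^m,
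\]
be the multilinear extension of $f_j$. The operator $P_d$ is the orthogonal projection onto the span of the characters $x^S$ with $|S|=d$.

\section{Sharp bias with a constant honest fraction}
\label{sec:rates}

Our main result applies to every protocol in this model, whatever cryptographic assumptions it uses.

\begin{theorem}[Square-root lower bound]
\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $r\ge1$, $n\ge C\log(2r)$, and $0<\gamma\le10^{-3}$. For every $n$-party, $r$-round protocol $\Pi$ with $\gamma$-agreement, there is a static fail-stop adversary $\mathsf A$ such that
\begin{equation}
 \bias(\Pi,\mathsf A)\ge\frac{c}{\sqrt r}.
 \label{eq:main}
\end{equation}
The adversary always leaves at least $n/1000$ parties honest. It silences parties at no more than one point of the execution, and its size is polynomial in $n$, $r$, and $|\Pi|$.
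\end{theorem}

For the matching protocol, assume signatures and a constant-round protocol for secure computation with identifiable abort against any number of corruptions. Such protocols follow from standard assumptions; see, for example, \citet{CRSW22}.

\begin{corollary}[Optimal bias]
\label{cor:sharp}
Make these assumptions, and fix $0<\gamma\le10^{-3}$. There is $c'>0$ such that the following holds whenever $n,r$ are polynomially bounded in the security parameter and $C\log(2r)\le n\le c'r$. Against polynomial-size malicious adversaries that statically corrupt at most $(1-\gamma)n$ parties, the optimal bias of an efficient $r$-round protocol is $\Theta(r^{-1/2})$, up to a negligible term. The constant in the upper bound depends on $\gamma$.
\end{corollary}

The upper bound is the known majority construction. Appendix~\ref{app:upper} includes its short analysis so that both bounds are stated with the same round count.

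\section{An explicit family of attacks}
\label{sec:attacks}

Each attack examines a random restriction of the backup functions. It uses what it sees to choose when to abort and which blocks to keep. We first describe a general way to do this, and then list the choices needed in the proof.

Draw $y\in\{-1,0,1\}^m$ independently of the tapes, with independent coordinates satisfying
\[
 \Prob(y_i=-1)=\Prob(y_i=1)=\frac1{200}.
\]
For $\lambda\in\mathbb C$, define a function on $\{-1,1\}^m$ by
\begin{equation}
 f_j^{y,\lambda}(x)=F_j(z),\qquad
 z_i=\begin{cases}\lambda y_i,&y_i\ne0,\\ x_i,&y_i=0.\end{cases}
 \label{eq:restriction}
\end{equation}
Its average over $x$ is $F_j(\lambda y)$. We write
\[
 g_j=f_j^{y,1},\qquad A_j=F_j(y),\qquad Z=\{i:y_i=-1\}.
\]
By (B1), a nonempty coalition containing all blocks outside $Z$ knows the whole table $g_j$, and hence its average $A_j$, in round $j$. Also, $A_r=Y$. Expectations are over the tapes and $y$ unless a subscript indicates otherwise.

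A \emph{test of weight $L>0$} is a sequence of functions $\psi_j:\{-1,1\}^m\to\R$, $0\le j\le r$, such that $\psi_j$ is determined by $(y,g_0,\ldots,g_j)$ and $\sum_j\|\psi_j\|_1\le L$ always. A test has a \emph{lag} $\tau\in\{0,1\}$, and we require $\psi_0=0$ when $\tau=1$. Call a set $H\subseteq[m]$ \emph{admissible} if $H\ne[m]$ and its blocks contain at least $n/1000$ parties. A test, a number $\lambda\in[-1,\frac12]$, and a sign $\sigma\in\{-1,1\}$ specify the following attack.
\begin{enumerate}
\item Draw $y$. For each $i$ with $y_i\ne0$, independently draw $w_i\in\{-1,1\}$ with mean $\lambda y_i$. Let $H=\{i\in Z:w_i=1\}$. If $H$ is admissible, corrupt all blocks outside $H$. Otherwise corrupt nobody and stop.
\item Draw $U$ uniformly from $[0,1)$. As soon as $g_j$ is known, assign to the pairs $(j,x)$ consecutive unused subintervals of $[0,1)$, of lengths $2^{-m}(\sigma\psi_j(x))_+/L$.
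\item If $U$ falls in the interval of $(j,x)$, replace $x_i$ by $w_i$ wherever $y_i\ne0$. Call the result $x\circ w$, and impose $f_{j-\tau}(x\circ w)$. If $U$ falls in no interval, let the execution finish.
\end{enumerate}
The intervals fit because the test has weight $L$. The last step is permitted by (B2), since $(x\circ w)_i=1$ on $H$.

\paragraph{Spectral tests.}
For each $0\le j\le r$ and $1\le d\le m$, take the test with lag zero whose only nonzero term is
\begin{equation}
 \psi_j=\frac{P_dg_j}{\|P_dg_j\|_2},
 \label{eq:spectral-test}
\end{equation}
where $0/0=0$. It has weight one.

\paragraph{Prediction tests.}
Put $V_0=0$ and $X_0=\E[Y\mid A_0]$. For $1\le j\le r$, define recursively
\begin{equation}
\begin{aligned}
 X_j^-&=\E[Y\mid A_{j-1},V_{j-1}],&
 X_j&=\E[Y\mid A_{j-1},V_{j-1},A_j],\\
 \Delta_j&=X_j-X_j^-,&
 V_j&=V_{j-1}+\frac{\lceil2r\Delta_j^2\rceil}{2r}.
\end{aligned}
\label{eq:predictor}
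\end{equation}
Let $\xi_j=\Delta_j\one\{V_{j-1}<1\}$ and $\xi_0=0$. Since $|\Delta_j|\le1$ and $V_j\ge\sum_{k\le j}\Delta_k^2$, we always have $\sum_j\xi_j^2\le2$. Split this sequence according to magnitude:
\[
 \xi_j^{(0)}=\xi_j\one\{\sqrt r\,|\xi_j|\le1\},\qquad
 \xi_j^{(k)}=\xi_j\one\{2^{k-1}<\sqrt r\,|\xi_j|\le2^k\}\quad(k\ge1).
\]
Only finitely many levels are nonzero, and each satisfies
\begin{equation}
 \max_j|\xi_j^{(k)}|\le\frac{2^k}{\sqrt r},\qquad
 \sum_j|\xi_j^{(k)}|\le\frac{4\sqrt r}{2^k}.
 \label{eq:levels}
\end{equation}
For each $k$, the constant functions $\psi_j\equiv\xi_j^{(k)}$ form a test of weight $4\sqrt r\,2^{-k}$. We give it lag one.

\paragraph{Opening attacks.}
For $\sigma\in\{-1,1\}$, draw $y$. If $Z$ is admissible, corrupt the blocks outside $Z$, and silence all of them from round one with probability $(\sigma(X_0-\frac12))_+$. Otherwise corrupt nobody. We also include, for each fixed admissible set, the attack that corrupts its complement and always silences it from round one.

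\medskip
Let $\mathfrak A$ consist of the attack that does nothing, the opening attacks, and the attacks given by the spectral and prediction tests for all $\lambda\in[-1,\frac12]$ and both signs. Define
\begin{equation}
 b=\sup_{\mathsf A\in\mathfrak A}\bias(\Pi,\mathsf A),\qquad
 \eta=2e^{-m/4000^2},\qquad \alpha=4b+2\eta.
 \label{eq:alpha}
\end{equation}
The term $\eta$ accounts for inadmissible sets.

\begin{lemma}
\label{lem:test}
For every spectral or prediction test, with weight $L$ and lag $\tau$,
\begin{equation}
 \left|\E\sum_{j=\tau}^r\left\langle\psi_j,\,f_{j-\tau}^{y,\lambda}-Y\right\rangle\right|
 \le\alpha L,\qquad -1\le\lambda\le\tfrac12.
 \label{eq:test}
\end{equation}
\end{lemma}

Appendix~\ref{app:attacks} proves the lemma and implements the attacks by polynomial-size circuits.

\section{Private backup values cannot improve the rate}
\label{sec:lower}

The expectation in \eqref{eq:test} is a polynomial in $\lambda$, because neither the test nor the law of $y$ depends on $\lambda$. The adversary observes the restriction at $\lambda=1$, but the attack with this parameter would leave nobody honest. The following lemma bridges the gap.

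\begin{lemma}
\label{lem:circles}
If a polynomial $u$ satisfies $|u|\le a$ on $[-1,\frac12]$ and $|u|\le B$ on the complex disc $|\lambda|\le5$, then
\[
 |u(1)|\le a^{5/9}B^{4/9}.
\]
\end{lemma}

Using only the fact that backup values are bits to estimate $B$ would lose a power of $\alpha$. Instead we estimate $B$ by the random quantity
\[
 M_j=\max_{1\le d\le m}2^{-d/2}\|P_df_j\|_2.
\]
Applied to the spectral tests one degree at a time, Lemma~\ref{lem:circles} then gives $\E M_j\le60\,\alpha^{5/9}(\E M_j)^{4/9}$. This yields a bound that is linear in $\alpha$.

\begin{proposition}
\label{prop:spectral}
Let $C_0=60^{9/5}$. For every $0\le j\le r$ and every complex $\lambda$ with $|\lambda|\le5$,
\begin{equation}
 \E|F_j(\lambda y)-F_j(0)|\le\E M_j\le C_0\alpha.
 \label{eq:spectral}
\end{equation}
\end{proposition}

On the other hand, the averages $A_j$ say little about $Y$ at the start and determine it at the end. Their prediction increments must therefore have total second moment bounded away from zero.

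\begin{proposition}
\label{prop:prediction}
The increments $\xi_j$ satisfy
\begin{equation}
 \E\sum_{j=1}^r\xi_j(Y-A_{j-1})=\E\sum_{j=1}^r\xi_j^2\ge\frac1{12}-\alpha.
 \label{eq:prediction}
\end{equation}
\end{proposition}

Lemma~\ref{lem:circles} and Proposition~\ref{prop:spectral} are proved in Appendix~\ref{app:spectral}, and Proposition~\ref{prop:prediction} in Appendix~\ref{app:prediction}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each level $k\ge0$, consider the polynomial
\[
 u_k(\lambda)=\E\sum_{j=1}^r\xi_j^{(k)}\left(Y-F_{j-1}(\lambda y)\right).
\]
Lemma~\ref{lem:test} and \eqref{eq:levels} give $|u_k|\le4\alpha\sqrt r\,2^{-k}$ on $[-1,\frac12]$. For $|\lambda|\le5$, compare with the value at zero and use \eqref{eq:levels} and \eqref{eq:spectral}:
\[
 |u_k(\lambda)|
 \le|u_k(0)|+\frac{2^k}{\sqrt r}\sum_{j=1}^r\E|F_{j-1}(\lambda y)-F_{j-1}(0)|
 \le(4+C_0)\alpha\sqrt r\,2^k.
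\]
By Lemma~\ref{lem:circles},
\[
 |u_k(1)|\le(4+C_0)\alpha\sqrt r\,2^{-5k/9}\,2^{4k/9}
 =(4+C_0)\alpha\sqrt r\,2^{-k/9}.
\]
These bounds are summable in $k$, so the decomposition into levels costs no logarithm. The left side of \eqref{eq:prediction} equals $\sum_ku_k(1)$. Hence
\[
 \frac1{12}\le\alpha+\frac{4+C_0}{1-2^{-1/9}}\,\alpha\sqrt r,
\]
and $\alpha\ge c_1/\sqrt r$ for an absolute constant $c_1>0$ that does not depend on $m$.

Now choose $m=\lceil C\log(2r)\rceil\le n$, with $C$ so large that $\eta\le c_1/(4\sqrt r)$ for all $r\ge1$. Then \eqref{eq:alpha} gives $b\ge c_1/(8\sqrt r)$, so some attack in $\mathfrak A$ has bias at least $c_1/(16\sqrt r)$. Since $2^m$ is polynomial in $r$, Appendix~\ref{app:implementation} implements this attack in polynomial size with bias at least $c_1/(32\sqrt r)$.
\end{proof}

\section{Round complexity and partial fairness}
\label{sec:consequences}

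Theorem~\ref{thm:main} also limits the weaker notion of fairness introduced by \citet{GK12} and studied for many parties by \citet{BLOO11}. A protocol is \emph{$1/p$-secure} if each efficient adversary has an efficient simulator in the fully fair ideal model, such that no efficient test distinguishes the two executions with advantage more than $1/p$ plus a negligible term.

\begin{corollary}
\label{cor:rounds}
Let $0<\gamma\le10^{-3}$, and consider efficient $r$-round protocols with $\gamma$-agreement and polynomial-size adversaries that corrupt at most $(1-\gamma)n$ parties. If a coin-flipping protocol has bias at most $\epsilon$, then
\[
 r\ge\min\left\{c^2\epsilon^{-2},\ \tfrac12e^{n/C}\right\}.
\]
If a protocol computes the parity of $n$ bits with $1/p$-security, where $p$ is polynomially bounded, then the same inequality holds with $\epsilon=2/p$ for all large values of the security parameter.
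\end{corollary}

\begin{proof}
If $r\le\frac12e^{n/C}$, then Theorem~\ref{thm:main} applies and gives $\epsilon\ge c/\sqrt r$. For parity, let each party choose a uniform input from its tape. The ideal output is uniform, since the honest inputs are independent of those submitted by the simulator. The real protocol is thus a coin-flipping protocol with bias at most $1/p$ plus a negligible term.
\end{proof}

In particular, $\Omega(p^2)$ rounds are necessary once $n$ exceeds a sufficiently large constant multiple of $\log p$.

\section{Discussion}

Private backup values help only when a coalition cannot average away their noise. With logarithmically many parties and a small honest fraction, fairness itself forces this noise into high Fourier degrees, where a random restriction followed by averaging removes it. The protocol then obeys the same square-root bound as one whose backup values are public.

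We have not optimized the constants, and the polynomial bounding the size of the attack has a very large degree. The theorem makes no assertion for honest fractions between $10^{-3}$ and $\frac12$. It also leaves the dependence on $\gamma$ undetermined: our attack aborts once, while the majority protocol permits about $1/\gamma$ useful aborts.

\clearpage
\appendix

\section{Analysis and implementation of the attacks}
\label{app:attacks}

\subsection{From tests to bias}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
The blocks belong to $H$ independently, each with probability
\[
 \frac1{200}\cdot\frac{1-\lambda}2\in\left[\frac1{800},\frac1{200}\right].
\]
We have $\frac1{800}-\frac1{1000}=\frac1{4000}$. Moreover $n_i\le2n/m$, so $\sum_in_i^2\le2n^2/m$. Hoeffding's inequality gives
\begin{equation}
 \Prob(H\text{ is not admissible})\le e^{-m/4000^2}+200^{-m}\le\eta.
 \label{eq:admissible}
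\end{equation}
For $\lambda=-1$ we have $H=Z$, so the same bound holds for $Z$.

Run the attacked and uninterrupted executions on the same tapes. The adversary's views in the two executions coincide until it silences a party. Put
\[
 Q_\sigma=\frac1L\sum_{j=\tau}^r2^{-m}\sum_x(\sigma\psi_j(x))_+
 \left(f_{j-\tau}(x\circ w)-Y\right).
\]
This is defined for all $(y,w)$, and $|Q_\sigma|\le1$. Averaging over $U$ shows that the expected output under the attack is
\[
 \E Y+\E\left[Q_\sigma\one\{H\text{ is admissible}\}\right].
\]
This number and $\E Y$ are both within $b$ of $\frac12$. By \eqref{eq:admissible}, $|\E Q_\sigma|\le2b+\eta$.

Conditionally on $y$ and the tapes, multilinearity gives $\E_wf_{j-\tau}(x\circ w)=f_{j-\tau}^{y,\lambda}(x)$. The test does not depend on $w$. Thus the expectation in \eqref{eq:test} equals $L(\E Q_1-\E Q_{-1})$, whose absolute value is at most $L(4b+2\eta)$.
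\end{proof}

\subsection{Circuit size and imperfect agreement}
\label{app:implementation}

Let $m=\lceil C\log(2r)\rceil$. To compute $g_j$, the adversary simulates at most $2^m$ continuations among corrupted parties. The Fourier coefficients of $g_j$ and the spectral tests then take time polynomial in $2^m$.

In \eqref{eq:predictor}, each $A_j$ takes at most $2^m+1$ values, and each $V_j$ takes at most $2r^2+1$ values. The quantities $V_j$ and $\xi_j^{(k)}$ are fixed functions of $(A_{j-1},V_{j-1},A_j)$, and $X_0$ is a fixed function of $A_0$. These functions are stored as tables with polynomially many entries. The values of $V_j$ are stored exactly.

The remaining real numbers are used only as sampling probabilities, and there are $O(m+r2^m)$ of them in one execution. Approximating them to $O(m+\log r)$ binary digits changes the law of the output by at most $c_1/(32\sqrt r)$ in total variation. The resulting circuit has size polynomial in $n$, $r$, and $|\Pi|$.

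Finally, suppose that agreement fails with probability at most $\nu$ for each fixed pair $(j,T)$. Define $Y$ to be the output of party one in the uninterrupted execution. The analysis applies unchanged to idealized attacks that are told $Y$ in round $r$ and whose outcome is, by definition, the imposed backup value, or $Y$ if none is imposed. By a union bound over the pairs $(j,x)$, the actual honest outputs equal this outcome except with probability $(r+1)2^m\nu$. The lower bound decreases by at most this amount, which is negligible when $\nu$ is negligible and $r$ is polynomially bounded.

\section{The spectral bound}
\label{app:spectral}

\subsection{Extrapolation from an interval}

\begin{proof}[Proof of Lemma~\ref{lem:circles}]
Let $\lambda(z)=-\frac14+\frac38(z+z^{-1})$. This function maps the unit circle onto $[-1,\frac12]$, and $\lambda(3)=1$. On the circle $|z|=3^{9/4}<12$, it satisfies
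\[
 |\lambda(z)|\le\frac14+\frac38\left(12+\frac1{12}\right)<5.
\]
Apply Hadamard's three-circles theorem to $u(\lambda(z))$ with radii $1$, $3$, and $3^{9/4}$. The exponent of the outer bound is $\log3/\log3^{9/4}=4/9$.
\end{proof}

\subsection{Moments of a random restriction}

Fix $j$ and the tapes, and omit the subscript $j$. Since $y^W=0$ unless $y_i\ne0$ for all $i\in W$, expanding \eqref{eq:restriction} shows that the Fourier coefficient of $f^{y,\lambda}$ at $S$ is
\[
 \one\{y_i=0\text{ for all }i\in S\}
 \sum_{W\subseteq[m]\setminus S}\widehat f(S\cup W)\lambda^{|W|}y^W.
\]
The indicator has mean $0.99^{|S|}$ and is independent of the sum. Also, $\E_y[y^Wy^{W'}]$ equals $100^{-|W|}$ if $W=W'$, and zero otherwise. For $d\ge1$, we obtain
\begin{align}
 \E_yP_dg&=0.99^dP_df,
 \label{eq:first-moment}\\
 \E_y\|P_df^{y,\lambda}\|_2^2
 &=0.99^d\sum_{k=0}^{m-d}\binom{d+k}{d}
 \left(\frac{|\lambda|^2}{100}\right)^k\|P_{d+k}f\|_2^2.\notag
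\end{align}
By definition, $\|P_{d+k}f\|_2^2\le2^{d+k}M^2$. If $|\lambda|\le5$, then $|\lambda|^2/100\le\frac14$, and therefore
\begin{equation}
 \E_y\|P_df^{y,\lambda}\|_2^2
 \le2^dM^2\sum_{k\ge0}\binom{d+k}{d}2^{-k}=2^{2d+1}M^2.
 \label{eq:second-moment}
\end{equation}
The same orthogonality, applied at $S=\varnothing$, gives
\begin{equation}
 \E_y|F(\lambda y)-F(0)|^2
 =\sum_{k=1}^m\left(\frac{|\lambda|^2}{100}\right)^k\|P_kf\|_2^2
 \le M^2\sum_{k\ge1}2^{-k}=M^2.
 \label{eq:mean-moment}
\end{equation}

\subsection{The self-improving inequality}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
The first inequality in \eqref{eq:spectral} follows from \eqref{eq:mean-moment} by Cauchy-Schwarz in $y$ and averaging over the tapes.

For the second, fix $j$ and $1\le d\le m$. Let $\psi_j$ be the spectral test \eqref{eq:spectral-test}, and put
\[
 u(\lambda)=\E\langle\psi_j,f_j^{y,\lambda}\rangle
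 =\E\langle\psi_j,P_df_j^{y,\lambda}\rangle,
\]
where the pairing is linear in its second argument. Since $d\ge1$, the function $\psi_j$ is orthogonal to the constant $Y$. Lemma~\ref{lem:test} thus gives $|u|\le\alpha$ on $[-1,\frac12]$. Since $\|\psi_j\|_2\le1$, Cauchy-Schwarz and \eqref{eq:second-moment} give
\[
 |u(\lambda)|\le\E\|P_df_j^{y,\lambda}\|_2\le2^{d+1/2}\,\E M_j,\qquad|\lambda|\le5.
\]
At $\lambda=1$, Jensen's inequality in $y$ and \eqref{eq:first-moment} yield
\[
 u(1)=\E\|P_dg_j\|_2\ge0.99^d\,\E\|P_df_j\|_2.
\]
Lemma~\ref{lem:circles} now implies
\[
 2^{-d/2}\,\E\|P_df_j\|_2
 \le2^{2/9}\left(\frac{2^{-1/18}}{0.99}\right)^d\alpha^{5/9}(\E M_j)^{4/9}.
\]
The ratio in parentheses is less than $0.98$. Bound the maximum defining $M_j$ by the sum over $d\ge1$ to obtain
\[
 \E M_j\le49\cdot2^{2/9}\,\alpha^{5/9}(\E M_j)^{4/9}
 \le60\,\alpha^{5/9}(\E M_j)^{4/9}.
\]
As $0\le M_j\le1$, the expectation is finite, and $\E M_j\le60^{9/5}\alpha$.
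\end{proof}

\section{The prediction bound}
\label{app:prediction}

\subsection{The initial prediction}

We first show that
\begin{equation}
 \E(Y-X_0)^2\ge\tfrac14-2\alpha.
 \label{eq:initial}
\end{equation}
This is the only step that uses the independence of the tapes. Put $\chi=X_0-\frac12$. Let $Y'=f_0(x)$, where $x_i=1$ exactly for $i\in Z$.

The opening attack with sign $\sigma$ changes the expected output by
\[
 \E\left[(\sigma\chi)_+(Y'-Y)\one\{Z\text{ is admissible}\}\right],
\]
which has absolute value at most $2b$. Using both signs and \eqref{eq:admissible}, we find $|\E\chi(Y'-Y)|\le\alpha$.

Given $y$, the value $Y'$ depends only on the tapes of the blocks in $Z$, while $\chi$ depends only on the other tapes. They are therefore conditionally independent. If $Z$ is admissible, the attack that always silences its complement belongs to $\mathfrak A$, so $|\E[Y'\mid y]-\frac12|\le b$. It follows that $|\E\chi(Y'-\frac12)|\le b+\eta\le\alpha$. Consequently,
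\[
 \E\chi^2=\E\chi\left(Y-\tfrac12\right)\le2\alpha.
\]
Since $Y$ is a bit, $\E(Y-X_0)^2=\E X_0(1-X_0)=\frac14-\E\chi^2$. This proves \eqref{eq:initial}.

\subsection{The accumulated increments}

\begin{proof}[Proof of Proposition~\ref{prop:prediction}]
Let $\mathcal G_0$ be the $\sigma$-field generated by $A_0$. For $j\ge1$, let $\mathcal G_j^-$ be generated by $(A_{j-1},V_{j-1})$, and $\mathcal G_j$ by $(A_{j-1},V_{j-1},A_j)$. The fields $\mathcal G_j$ need not increase. However, $V_j$ is $\mathcal G_j$-measurable, so
\[
 \mathcal G_j^-\subseteq\mathcal G_{j-1}\cap\mathcal G_j.
\]
Write $I_j=\one\{V_{j-1}<1\}$ for $1\le j\le r+1$. This sequence is nonincreasing, and $I_1=1$.

For $1\le j\le r$, the increment $\xi_j=I_j\Delta_j$ is $\mathcal G_j$-measurable and has conditional mean zero given $\mathcal G_j^-$. Both $A_{j-1}$ and $X_j^-$ are $\mathcal G_j^-$-measurable. Hence
\[
 \E\xi_j(Y-A_{j-1})=\E\xi_jX_j=\E\xi_j(X_j-X_j^-)=\E\xi_j^2,
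\]
which gives the equality in \eqref{eq:prediction}.

Conditional expectation minimizes mean squared error, and both $I_j$ and $X_j^-$ are $\mathcal G_{j-1}$-measurable. Therefore
\begin{align*}
 \E\xi_j^2&=\E I_j(Y-X_j^-)^2-\E I_j(Y-X_j)^2\\
 &\ge\E I_j(Y-X_{j-1})^2-\E I_j(Y-X_j)^2.
\end{align*}
Since $A_r=Y$, we have $X_r=Y$. Summation by parts gives
\[
 \E\sum_{j=1}^r\xi_j^2
 \ge\E(Y-X_0)^2-\E\sum_{j=1}^r(I_j-I_{j+1})(Y-X_j)^2
 \ge\E(Y-X_0)^2-\Prob(V_r\ge1).
\]
On the event $V_r\ge1$, let $J$ be the first index with $V_J\ge1$. Then $\xi_j=\Delta_j$ for $j\le J$, and the rounding in \eqref{eq:predictor} contributes at most $\frac12$ to $V_J$. Thus $\sum_j\xi_j^2\ge\frac12$ on this event, and $\Prob(V_r\ge1)\le2\,\E\sum_j\xi_j^2$. Together with \eqref{eq:initial}, this yields
\[
 3\,\E\sum_{j=1}^r\xi_j^2\ge\frac14-2\alpha,
\]
and the proposition follows.
\end{proof}

\section{The matching protocol}
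\label{app:upper}

We recall the majority protocol \citep{ABCGM85} with threshold sharing, following the approach of \citet{BOO15}.

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The lower bound is Theorem~\ref{thm:main}, together with Appendix~\ref{app:implementation} if agreement has negligible error. For the upper bound, let $h=\lceil\gamma n\rceil$, and let $\ell$ be the largest odd integer not exceeding $r/2$. The parties maintain a public active set $S$, initially $[n]$, and open $\ell$ signs in turn.

In a \emph{dealing step}, the active parties use secure computation with identifiable abort to sample fresh uniform values for all unopened signs. Each value is Shamir-shared so that $|S|-h+1$ shares reconstruct it. Each share is signed, along with its position and owner, under a fresh key whose verification part is public. If the computation aborts, the identified party is removed from $S$ and the step is repeated.

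In an \emph{opening round}, the active parties broadcast their shares of the next sign. If at least $|S|-h+1$ valid shares appear, the sign is opened. Otherwise at least $h$ parties have failed to provide a valid share. They are removed, and a new dealing step begins. The output is one if the sum of the $\ell$ opened signs is positive, and zero otherwise.

Honest parties are never removed. There are thus at most $n$ dealing steps and at most $k=\lfloor n/h\rfloor\le1/\gamma$ failed openings. If a dealing step takes $c_0$ rounds, the protocol uses at most $\ell+(c_0+1)n$ rounds. This is at most $r$ when $c'=1/(2c_0+2)$.

By sequential composition \citep{Canetti00} and unforgeability, we may treat the dealing steps as ideal and all accepted shares as correct, at the cost of a negligible term. At most $|S|-h$ active parties are corrupted, so the adversary has no information about a dealt sign before its opening round. Let $\rho_i$ be the value dealt for position $i$ at the first attempt to open that position. Then $\rho_1,\ldots,\rho_\ell$ are independent and uniform, and the opened sequence differs from them in at most $k$ positions. The bias is at most
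\[
 \Prob\left(\Bigl|\sum_{i=1}^\ell\rho_i\Bigr|\le2k\right)
 \le\frac{2k+1}{\sqrt\ell}
 =O\left(\frac1{\gamma\sqrt r}\right).\qedhere
\]
\end{proof}

\end{document}
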